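\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\init}{\mathrm{in}}
\newcommand{\uloc}{\mathrm{ul}}
\newcommand{\app}{\mathrm{ap}}
\DeclareMathOperator{\dv}{div}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\kern-0.25ex|\kern-0.25ex|#1|\kern-0.25ex|\kern-0.25ex|}
\newcommand{\low}[1]{[\![#1]\!]}

\title{Well-posedness of the Prandtl equation\\ with optimal normal regularity}
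\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Prandtl equation is locally well-posed for data that are Gevrey $2$ in the tangential variable $x$ and uniformly locally $H^{-1}$ in the normal variable $y$. The result holds in every dimension and for general outer flows. It requires no structural assumption, no decay in $y$ and no compatibility condition. The exponent $-1$ is sharp: for $s<-1$, smooth data that are arbitrarily small in Gevrey $2$ with values in $H^s$ generate arbitrarily large solutions in an arbitrarily short time.
\end{abstract}

\section{Introduction}

This paper deals with the Cauchy problem for the Prandtl equation
\begin{equation}\label{eq:P}
\pa_t u+u\cdot\nabla u+v\pa_y u-\pa_y^2u=f,\qquad \dv u+\pa_y v=0,\qquad (u,v)|_{y=0}=0,
\end{equation}
for $x\in\R^d$ and $y\in\R_+$. The tangential velocity $u$ takes values in $\R^d$, and $\nabla$, $\dv$ act on $x$ only. The physical cases are $d=1$ and $d=2$. In boundary layer theory, the source $f=f(t,x)$ comes from the trace $U^E$ of an Euler flow, to which $u$ is matched:
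\begin{equation}\label{eq:match}
f=\pa_tU^E+U^E\cdot\nabla U^E,\qquad \lim_{y\to\infty}u=U^E .
\end{equation}

The term $v\pa_yu$ loses one tangential derivative, and much of the literature is devoted to the regularity in $x$ needed to make up for this loss. For $d=1$ and data monotonic in $y$, finite regularity is enough \cite{OS,AWXY,MW}. General analytic data were treated in \cite{SC,LCS,KV}. On the other hand, G\'erard-Varet and Dormy \cite{GD} found that linear perturbations of a non-monotonic shear flow with frequency $k$ can grow at rate $\sqrt k$, which singles out the Gevrey class $2$; see \cite{DK} for a recent non-existence result for the linearized problem. After the works \cite{GM,LY} on data with non-degenerate critical points, Dietert and G\'erard-Varet \cite{DG} reached this class for $d=1$ with no structural assumption. Li, Masmoudi and Yang \cite{LMY} did the same for $d=2$ and $U^E=0$. Later Gevrey $2$ results concern small solutions over long times \cite{WWZ,PX} and compressible layers \cite{WZ}.

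All these Gevrey theorems are demanding in the normal variable. In \cite{DG}, the Gevrey norm carries one $y$-derivative and a large polynomial weight. The vorticity must also lie in a weighted $H^6$ space, and several compatibility conditions are imposed at the wall. In \cite{LMY}, the Gevrey norm carries five weighted $y$-derivatives, again with compatibility conditions. This excludes basic examples such as the impulsive start $u|_{t=0}=U^E(0,x)$, a vortex sheet parallel to the wall, or a thin jet modelled by a Dirac mass in $y$. To our knowledge, incompatible data without structure have only been handled under analyticity in $x$ \cite{CLS}.

Our purpose is to find out how much of this is necessary. We show that decay and compatibility can be dropped altogether, and that the exact Sobolev threshold in $y$ is $H^{-1}$.

\section{Result}

Let $\BB$ be a Banach space and $\tau>0$. For a smooth map $g:\R^d\to\BB$, we write $\|\nabla^jg\|_\BB=\max_{|\gamma|=j}\|\pa_x^\gamma g\|_\BB$ and
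\[
|g|_{\tau,x}=\sum_{j\ge0}\frac{\tau^j}{(j!)^2}\|\nabla^jg(x)\|_\BB,\qquad \|g\|_{G_\tau(\BB)}=\sup_{x\in\R^d}|g|_{\tau,x}.
\]
Let $L^2_\uloc$ be the space of functions on $\R_+$ with $\sup_{m\in\N}\|g\|_{L^2(m,m+1)}<\infty$, and let
\[
H^{-1}_\uloc=\{g_0+\pa_yg_1:\ g_0,g_1\in L^2_\uloc\}
\]
with the quotient norm. It contains $H^{-1}(\R_+)$, every $L^p(\R_+)$ with $1\le p\le\infty$, and all measures whose mass on unit intervals is bounded. For functions of $y$ at a time $t>0$, we set
\[
\low{g}=\|g\|_{L^2_\uloc}+t^{1/4}\|g\|_{L^\infty},\qquad \rho(t,y)=1+t^{1/8}y .
\]
A \emph{Gevrey solution} on $(0,T]$, $T\le1$, with datum $u_\init$ is a classical solution of \eqref{eq:P} for $0<t\le T$ with the following three properties. First, $u(t,x,\cdot)\to u_\init(x,\cdot)$ in $H^{-1}(0,R)$ as $t\to0$, for all $x$ and $R$. Second,
\begin{equation}\label{eq:high}
\ee^{-\beta y^2}u\in G_\tau\big(L^2((0,T)\times\R_+)\big)\quad\text{for some }\beta,\tau>0 .
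\end{equation}
Third, for some constant $C$ and all $(t,x)$,
\begin{equation}\label{eq:low}
|v|\le Ct^{-1/4}\rho,\qquad \low{\rho^{-j}\nabla^j\pa_y^ku}\le Ct^{-(k+1)/2}\quad\text{for } j\le1,\ j+k\le2 .
\end{equation}

\begin{thm}\label{thm:main}
Let $d\ge1$, $0<\tau_1<\tau_0$, $0<\alpha<1$ and $M>0$. There are $T,C>0$ such that, whenever
\[
\|u_\init\|_{G_{\tau_0}(H^{-1}_\uloc)}+\|f\|_{G_{\tau_0}(C^{\alpha/2}([0,1]))}\le M,
\]
equation \eqref{eq:P} has a unique Gevrey solution on $(0,T]$ with datum $u_\init$. Moreover:
\begin{enumerate}
\item[(i)] For every $R>0$,
\[
u\in G_{\tau_1}\Big(C([0,T];H^{-1}(0,R))\cap L^2((0,T)\times(0,R))\Big),
\]
and $u$ depends continuously on $(u_\init,f)$ in this space. For all $j\in\N$,
\begin{equation}\label{eq:pointwise}
|\nabla^ju(t,x,y)|\le C\,t^{-3/4}\,\ee^{Cy}\,\tau_1^{-j}(j!)^2 .
\end{equation}
\item[(ii)] If $u_\init\in G_{\tau_0}(L^\infty)$, then $u$ is bounded and \eqref{eq:pointwise} holds without the factor $t^{-3/4}$, with a constant depending also on this norm.
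\item[(iii)] Let $f=\pa_tU^E+U^E\cdot\nabla U^E$ with $U^E$ bounded and $C^1$. Assume that for each $x$, $u_\init(x,\cdot)-U^E(0,x)$ is a limit in $H^{-1}_\uloc$ of elements with bounded support. Then $u(t,x,y)\to U^E(t,x)$ as $y\to\infty$, for all $x$ and $t\in(0,T]$.
\end{enumerate}
\end{thm}

The normal regularity cannot be lowered.

\begin{thm}\label{thm:sharp}
Let $f=0$, $\tau_0>0$ and $s<-1$. There is $\chi\in C_c^\infty(\R^d\times(0,\infty))$ with the following property. For every $A>0$, there are smooth data $u^n_\init$, periodic in $x$ and compactly supported in $y>0$, that are bounded in $G_{\tau_0}(H^{-1}(\R))$, tend to $0$ in $G_{\tau_0}(H^s(\R))$, and whose solutions satisfy, on a common interval $(0,T_A]$,
\[
\limsup_{n\to\infty}\Big|\int u^n_1(t)\,\chi\,\dd x\,\dd y-A\Big|\le C_A\,t^{1/8}.
\]
In particular, there are data tending to $0$ in $G_{\tau_0}(H^s(\R))$ and times $t_n\to0$ at which the solutions are unbounded in the sense of distributions.
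\end{thm}

\textbf{Remarks.}
\begin{itemize}
\item Periodic data give periodic solutions, by uniqueness. A source given on a shorter time interval can be extended as a constant in time. The assumptions of \cite{DG} on $U^E$ imply ours on $f$ by interpolation, with a slightly smaller radius and a small $\alpha$.
\item The solutions constructed in \cite{DG,LMY} are Gevrey solutions in the above sense. Indeed, \eqref{eq:low} follows from their low order bounds, and the weights of \cite{DG} are compatible with \eqref{eq:high} since $\prod_{k\le j}(1+y/\sqrt k)\le\ee^{j+y^2}$. They therefore coincide with ours whenever both are defined.
\item Our assumption on the data is uniform in $y$. It covers the data of \cite{LMY}, and those of \cite{DG} whose Gevrey norm is finite with a weight independent of the order of differentiation. The weights of \cite{DG} also let high $x$-derivatives grow in $y$, provided that the low ones decay fast. Such data are covered by our uniqueness result (Proposition~\ref{prop:unique}), but not by our existence result. We do not study the propagation of decay rates.
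\item The scaling $u\mapsto\lambda^2u(\lambda^2t,x,\lambda y)$ would suggest the threshold $s=-3/2$. The true obstruction is a transfer from high to low normal frequencies. The same mechanism fixes the threshold $H^{-1}$ for the quadratic Schr\"odinger and heat equations on the line \cite{BT,MT}.
\end{itemize}

\textbf{Outline of the strategy.}
Let $Z$ solve
\[
(\pa_t+u\cdot\nabla+v\pa_y-\pa_y^2)Z=0,\qquad Z|_{y=0}=0,\qquad Z|_{t=0}=y,
\]
and take $z=Z(t,x,y)$ as the normal variable. If $w$ and $q$ denote $u$ and $\pa_yZ$ as functions of $(t,x,z)$, then \eqref{eq:P} becomes
\begin{equation}\label{eq:wq}
\begin{gathered}
Lw=f,\qquad Lq=q\dv w,\qquad L=\pa_t+w\cdot\nabla-q^2\pa_z^2,\\
w|_{z=0}=0,\qquad\pa_zq|_{z=0}=0,\qquad (w,q)|_{t=0}=(u_\init,1).
\end{gathered}
\end{equation}
This is a viscous version of the semi-Lagrangian coordinates of hydrostatic flows \cite{Br}, with a label that diffuses as in \cite{Co}. It is also a nonlinear counterpart of the auxiliary unknowns of \cite{DG,LMY}, which solve equations similar to the one for $\nabla Z$. Another change of normal variable, built on the outer flow alone, was used in \cite{KV}.

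The normal velocity has disappeared from \eqref{eq:wq}, and with it all integrals in the normal direction. This is why no decay is needed. The Gevrey index can be read off as follows. On the $j$-th tangential derivative, $\nabla$ costs a factor $j^2$, while inverting $L$ gains a factor $j$ if the radius decreases. So $q$ is worse than $w$ by a factor $j$. As $q$ enters the equation for $w$ undifferentiated, inverting $L$ there recovers this factor. To carry this out we only use the maximum principle and Schauder estimates at the scale $\sqrt t/j$.

For $H^{-1}$ data, the heat flow is square integrable in $(t,z)$ and no better, so that the quadratic terms are barely integrable. In the spirit of \cite{KT,DD}, we treat a finite number of Picard iterates in spaces that record this integrability, and solve for the remainder in sup norms. To return to the variable $y$ without losing Gevrey regularity, we prove that $(w,q)$ is analytic in $z$. Uniqueness is obtained separately, in the original variables.

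Section~\ref{sec:prelim} introduces the function spaces, and Section~\ref{sec:linear} contains the linear estimates. System \eqref{eq:wq} is solved in Section~\ref{sec:nonlinear}, and the bounds are transferred to $(u,v)$ in Section~\ref{sec:euler}. Theorems~\ref{thm:main} and~\ref{thm:sharp} are proved in Sections~\ref{sec:final} and~\ref{sec:sharp}.

\section{Preliminaries}\label{sec:prelim}

We begin with the tangential variable. Fix a smooth even symbol equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $P_K$ be the Fourier multiplier in $x$ obtained by evaluating it at $\xi/K$.

\begin{lemma}\label{lem:gevrey}
\begin{enumerate}
\item[(a)] For any bilinear product of norm at most one, $|g_1g_2|_{\tau,x}\le|g_1|_{\tau,x}|g_2|_{\tau,x}$. For $\tau'<\tau$, $|\pa_{x_i}g|_{\tau',x}\le4\tau(\tau-\tau')^{-2}|g|_{\tau,x}$.
\item[(b)] If $g$ is complex valued and $|g(x)|\ge\frac12$, then $|1/g|_{\tau,x}\le2\exp(2|g-g(x)|_{\tau,x})$.
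\item[(c)] $\sup_x\|(1-P_K)g\|_\BB\le C\ee^{-c\sqrt K}\|g\|_{G_\tau(\BB)}$ for $K\ge1$, where $C,c>0$ depend on $d,\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (a) follows from the Leibniz rule and from $(j+1)r^{j/2}\le2/(1-r)$ for $0<r<1$.

Item (b) is a simple case of norm-controlled inversion \cite{GK}. Let $g_*=g-g(x)$. Since $n!\,j_1!\cdots j_n!\le(j_1+\dots+j_n)!$ when all $j_i\ge1$, the Leibniz rule gives $|g_*^n|_{\tau,x}\le|g_*|_{\tau,x}^n/n!$. We then expand $1/g$ in powers of $g_*$.

For (c), note that $1-P_K=(1-P_K)(1-P_{K/4})^j$ and $\sup_x\|(1-P_{K/4})g\|_\BB\le CK^{-1}\sup_x\|\nabla g\|_\BB$. This gives the factor $C(Cj^2/(\tau K))^j$, and we take $j$ close to a small multiple of $\sqrt K$.
\end{proof}

We shall also use the Landau--Kolmogorov inequality, which extends to Banach-valued maps by duality:
\begin{equation}\label{eq:LK}
\sup_x\|\nabla g\|_\BB\le C_n\big(\sup_x\|g\|_\BB\big)^{1-1/n}\big(\sup_x\|\nabla^ng\|_\BB\big)^{1/n}.
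\end{equation}

We turn to functions of $(t,z)$, and write $\HH=\pa_t-\pa_z^2$. A \emph{box of size $\ell$} is a set $Q=[t_1,t_2]\times[z_1,z_1+\ell]$ with $z_1\ge0$ and $\frac34\ell^2\le t_2-t_1\le\ell^2$. Its enlargement is
\[
Q'=[t_1-\ell^2/8,t_2]\times[(z_1-\ell)_+,z_1+2\ell].
\]
On $Q$, and likewise on $Q'$, we use the scaled norms $|g|_{0,Q}=\sup_Q|g|$ and
\[
|g|_{\alpha,Q}=|g|_{0,Q}+\ell^\alpha\sup_{Q\times Q}\frac{|g(t,z)-g(t',z')|}{|t-t'|^{\alpha/2}+|z-z'|^\alpha},\qquad
|g|_{2+\alpha,Q}=\sum_{k\le2}\ell^k|\pa_z^kg|_{\alpha,Q}+\ell^2|\pa_tg|_{\alpha,Q}.
\]
All functions measured in these norms have the corresponding local regularity on $\{t>0,z\ge0\}$. If a box is covered by boundedly many boxes of comparable or larger size, its norm is controlled by the sum of theirs. The interior and boundary Schauder estimates \cite[Chapter IV]{LSU} give, after scaling,
\begin{equation}\label{eq:schauder}
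|g|_{2+\alpha,Q}\le C_\alpha\big(\ell^2|\HH g|_{\alpha,Q'}+|g|_{0,Q'}\big)\qquad\text{if } g|_{z=0}=0\text{ or }\pa_zg|_{z=0}=0 .
\end{equation}

In the construction of solutions, $T\le1$ is always a power of $1/4$. A \emph{cell} is a box
\[
Q=[r^2/4,r^2]\times[nr,(n+1)r],\qquad r=2^{-k}\le\sqrt T,\quad k,n\in\N,
\]
and we write $r_Q=r$, $z_Q=nr$. For $1\le p\le\infty$, $a\in\R$ and $\sigma\in\{\alpha,2+\alpha\}$, let
\[
\|g\|_{E^a_{p,\sigma}}=\sup_{m\in\N}\Big(\sum_{Q\subset(0,T]\times[m,m+1]}r_Q\big(r_Q^{-2a}|g|_{\sigma,Q}\big)^p\Big)^{1/p},
\]
where the sum is over cells, with the usual modification for $p=\infty$. We call the quantity under the supremum the norm on the strip $m$, and omit $\sigma$ when it plays no role.

\begin{lemma}\label{lem:E}
The following statements hold strip by strip, with constants independent of $T$.
\begin{enumerate}
\item[(a)] $E^a_p\subset E^{a'}_{p'}$ if $p\le p'$ and $a'\le a-\frac1{2p}+\frac1{2p'}$. Also $E^a_\infty\subset E^{a'}_p$ if $a'<a$.
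\item[(b)] $E^a_{p,\alpha}\cdot E^{a'}_{p',\alpha}\subset E^{a+a'}_{p'',\alpha}$ if $\frac1{p''}=\frac1p+\frac1{p'}$, and $\pa_z^kE^a_{p,2+\alpha}\subset E^{a-k/2}_{p,\alpha}$ for $k\le2$.
\item[(c)] If $g\in E^a_p$, then $t^{-a}\|g(t)\|_{L^p(m,m+1)}\lesssim\|g\|_{E^a_p}$, and this quantity tends to $0$ with $t$ when $p<\infty$. Moreover $E_p^{-1/p}\subset L^p((0,T)\times(m,m+1))$.
\end{enumerate}
\end{lemma}
\begin{proof}
The norm on a strip is the $\ell^p$ norm of the sequence $r_Q^{1/p-2a}|g|_{\sigma,Q}$, and a strip contains $1/r$ cells of size $r$. Hence (a) and (b) follow from $\ell^p\subset\ell^{p'}$ and H\"older's inequality. For (c), bound $g$ by its supremum on each cell. The contribution of the cells of size $r$ to a convergent sum tends to $0$ with $r$.
\end{proof}

\section{Linear estimates}\label{sec:linear}

\subsection{The heat equation}

Let $S_D$, $S_N$ be the heat flows on $\R_+$ with Dirichlet and Neumann conditions. Let $I_DF(t)=\int_0^tS_D(t-s)F(s)\,\dd s$, and define $I_N$ in the same way. On $H^{-1}_\uloc$ we have
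\begin{equation}\label{eq:SD}
S_D(g_0+\pa_zg_1)=S_Dg_0+\pa_zS_Ng_1 .
\end{equation}

\begin{lemma}\label{lem:heat}
The following maps are bounded, where $I$ is $I_D$ or $I_N$:
\begin{gather*}
S_D:H^{-1}_\uloc\to E^{-1/2}_{2,2+\alpha},\qquad S_D:L^\infty\to E^0_{\infty,2+\alpha},\\
I:E^a_{p,\alpha}\to E^{a+1}_{p,2+\alpha}\quad(a>-1),\qquad I:E^{-1}_{1,\alpha}\to E^{-1/8}_{1,2+\alpha}.
\end{gather*}
In each case, the strip $m'$ of the argument contributes to the strip $m$ of the image with a factor $O(\ee^{-|m-m'|/2})$.
\end{lemma}
\begin{proof}
Let $g=g_0+\pa_zg_1$ with $g_0,g_1$ supported in $[m',m'+1]$. Then
\[
\|S_Dg\|_{L^2((0,1)\times((m-1)_+,m+2))}\lesssim\ee^{-|m-m'|}(\|g_0\|_{L^2}+\|g_1\|_{L^2}).
\]
This follows from \eqref{eq:SD} and the energy identity if $|m-m'|\le4$, and from the Gaussian decay of the kernel otherwise. Interior estimates for the odd extension give $r_Q^3|S_Dg|^2_{2+\alpha,Q}\lesssim\int_{Q'}|S_Dg|^2$, and the sets $Q'$ have bounded overlap. This proves the first claim. The second follows from the kernel bound and \eqref{eq:schauder}.

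For the last two we use that, for every cell $Q$,
\begin{equation}\label{eq:cell}
|IF|_{2+\alpha,Q}\lesssim\sum_{P:\,r_P\le r_Q}\frac{r_P^3}{r_Q}\,\ee^{-|z_P-z_Q|/r_Q}\,|F|_{\alpha,P}.
\end{equation}
The right side dominates $r_Q^2|F|_{\alpha,Q'}$, so by \eqref{eq:schauder} it is enough to bound $IF$ at a point $(t,z)\in Q'$. If $r_P\le r_Q/4$, then $t-s\ge r_Q^2/16$ on $P$, and the heat kernel is $O(r_Q^{-1}\ee^{-|z_P-z_Q|/r_Q})$ there. If $r_P\ge r_Q/2$, the integral of the kernel over $P$ is $O(r_Q^2\ee^{-|z_P-z_Q|/r_Q})$. This gives \eqref{eq:cell}.

Give each cell $P$ the mass $r_P$. By \eqref{eq:cell}, the sequence $r_Q^{-2b}|IF|_{2+\alpha,Q}$ is bounded by the image of $r_P^{-2a}|F|_{\alpha,P}$ under the integral operator with kernel
\[
k(Q,P)=\mathbf 1_{r_P\le r_Q}\;r_P^{2a+2}r_Q^{-2b}\;r_Q^{-1}\ee^{-|z_P-z_Q|/r_Q}.
\]
Half of the exponential yields the factor $\ee^{-|m-m'|/2}$, and we keep the other half in $k$. If $b=a+1>0$, both $\sum_Pk\,r_P$ and $\sum_Qk\,r_Q$ are $O(\sum_{i\ge0}4^{-i(a+1)})$, and Schur's test applies. If $p=1$, $a=-1$ and $b=-\frac18$, only $\sum_Qk\,r_Q\lesssim\sum_{i\ge0}2^{-i/4}$ is needed.
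\end{proof}

\subsection{The transport-diffusion equation}

Fix $\tau>0$ and set
\[
\kappa=\frac1{16},\qquad M_j(t)=\frac{\tau^j\ee^{-(j+1)t^\kappa}}{(j!)^2},\qquad
Q_j(t,z)=[t-\ell^2,t]\times[z,z+\ell]\quad\text{with }\ell=\frac{\sqrt t}{2(j+1)}.
\]
For $\sigma\in\{0,\alpha,2+\alpha\}$, $a\in\R$ and $\nu\ge0$, we define
\[
\tn{g}_{\sigma,a,\nu}=\sup_{j\in\N}\ \sup_{0<t\le T,\,x,\,z}\ \frac{M_j(t)}{t^a(j+1)^\nu}\,|\nabla^jg(\cdot,x,\cdot)|_{\sigma,Q_j(t,z)} .
\]
These norms decrease with $\nu$, and $\tn g_{\sigma,a,\nu}\le T^\delta\tn g_{\sigma,a+\delta,\nu}$ for $\delta\ge0$. The next proposition is our main linear estimate. It gains one power of $j$ and almost one power of $t$.

\begin{proposition}\label{prop:linear}
Let $a,\Lambda>0$ and $\nu\ge0$. There are $T_*,C>0$ such that the following holds for $T\le T_*$. If $\tn c_{\alpha,-3/4,1}+\tn b_{\alpha,1/4,1}\le\Lambda$ and the right side of \eqref{eq:linear} is finite, then the equation
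\[
LW:=\pa_tW+c\cdot\nabla W-(1+b)\pa_z^2W=F,
\]
with homogeneous Dirichlet or Neumann condition, has a unique classical solution that is $O(t^a)$, and
\begin{equation}\label{eq:linear}
\tn W_{2+\alpha,a,\nu}\le C\tn F_{\alpha,a-1+\kappa,\nu+1}.
\end{equation}
\end{proposition}

We first collect the rules obeyed by these norms.

\begin{lemma}\label{lem:rules}
With constants independent of $T$ in (a)--(d):
\begin{enumerate}
\item[(a)] $\tn{\nabla g}_{\sigma,a,\nu+2}\lesssim\tn g_{\sigma,a,\nu}$ and $\tn{\pa_z^2g}_{\alpha,a-1,\nu+2}\lesssim\tn g_{2+\alpha,a,\nu}$.
\item[(b)] $\tn{g_1g_2}_{\alpha,a+a',\nu}\lesssim\tn{g_1}_{\alpha,a,\nu}\tn{g_2}_{\alpha,a',\nu}$.
\item[(c)] For $|\gamma|=j$, \ $M_j\,\big|[\pa_x^\gamma,g_1]g_2\big|\lesssim t^{a+a'}(j+1)^{\nu+1}\tn{g_1}_{0,a,\nu+1}\tn{g_2}_{0,a',\nu+2}$.
\item[(d)] If $g$ or $\pa_zg$ vanishes at $z=0$, then $\tn g_{2+\alpha,a,\nu}\lesssim\tn{\HH g}_{\alpha,a-1,\nu+2}+\tn g_{0,a,\nu}$.
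\item[(e)] $\tn g_{\sigma,a,0}\lesssim\|g\|_{G_\tau(E^a_{\infty,\sigma})}$ uniformly in $T$. Conversely, $\|g\|_{G_{\tau'}(E^a_{\infty,\sigma})}\lesssim\tn g_{\sigma,a,\nu}$ if $\tau'<\tau\ee^{-T^\kappa}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For times $s$ in $Q_j(t,z)'$ we have $s\ge t/2$ and $(j+1)(t^\kappa-s^\kappa)\le(j+1)(1-s/t)\le1$. The weights of index $j$ or $j+1$ are thus comparable at times $s$ and $t$. The set $Q_j(t,z)'$ is covered by boundedly many boxes $Q_j(s,z')$, or $Q_{j+1}(s,z')$, with such $s$. Now (a) and (d) follow from $M_j\lesssim(j+1)^2M_{j+1}$, from $\ell^{-2}=4(j+1)^2/t$ and from \eqref{eq:schauder}.

Next, $Q_j(t,z)\subset Q_l(t,z)$ for $l\le j$, and $\binom jlM_j\le\ee\binom jl^{-1}M_lM_{j-l}$. By the Leibniz rule, (b) and (c) reduce to
\[
\sum_{l=0}^j\binom jl^{-1}(l+1)^\nu(j-l+1)^\nu\lesssim(j+1)^\nu,\qquad
\sum_{l=1}^j\binom jl^{-1}(l+1)^{\nu+1}(j-l+1)^{\nu+2}\lesssim(j+1)^{\nu+1}.
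\]
The first sum, and the part $l>j/2$ of the second, are handled by $\binom jl\ge2^{\min(l,j-l)}$. For $1\le l\le j/2$ we use $\binom jl=\frac jl\binom{j-1}{l-1}\ge\frac jl2^{l-1}$.

For (e), a box $Q_j$ is covered by boundedly many larger cells. A cell is covered by $O((j+1)^3)$ boxes $Q_j$, and the resulting powers of $j+1$ are absorbed by the loss of radius.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
For small $T$ we have $|b|\le\frac12$. Uniqueness follows from the maximum principle on $[t_0,T]$, letting $t_0\to0$.

\emph{A priori estimate.} Let $n_W=\tn W_{2+\alpha,a,\nu}$ and $n_F=\tn F_{\alpha,a-1+\kappa,\nu+1}$. For $|\gamma|=j$,
\[
L\pa_x^\gamma W=\pa_x^\gamma F-[\pa_x^\gamma,c]\cdot\nabla W+[\pa_x^\gamma,b]\pa_z^2W .
\]
By Lemma~\ref{lem:rules}(a),(c),
\[
M_j|L\pa_x^\gamma W|\lesssim t^{a-1+\kappa}(j+1)^{\nu+1}\big(n_F+T^{1/4-\kappa}n_W\big).
\]
The maximum principle bounds $|\pa_x^\gamma W(t)|$ by $\int_0^t\sup_{x,z}|L\pa_x^\gamma W|\,\dd s$. Since
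\[
\int_0^t(j+1)s^{\kappa-1}M_j(s)^{-1}\dd s\le\kappa^{-1}M_j(t)^{-1},
\]
we get $\tn W_{0,a,\nu}\lesssim n_F+T^{1/4-\kappa}n_W$. On the other hand, $\HH W=F-c\cdot\nabla W+b\pa_z^2W$, so Lemma~\ref{lem:rules}(a),(b) gives
\[
\tn{\HH W}_{\alpha,a-1,\nu+2}\lesssim n_F+T^{1/4}n_W .
\]
By Lemma~\ref{lem:rules}(d), $n_W\lesssim n_F+T^{1/4-\kappa}n_W$. This is \eqref{eq:linear} for small $T$, provided that $n_W$ is finite.

\emph{Construction.} Let $D_i^{\pm}g=\pm\eps^{-1}(g(x\pm\eps e_i)-g(x))$ and $c_*(t)=\ee\Lambda t^{-3/4}\ge|c_i|$. We replace $c\cdot\nabla$ by the upwind operator
\[
\sum_i\big((c_i+c_*)D_i^--c_*D_i^+\big),
\]
and $F$ by $\chi(t/\eps)F$, where $\chi$ is smooth, zero on $[0,1]$ and one on $[2,\infty)$. The new problem is posed for $t\ge\eps$, with zero data. It is a family of uniformly parabolic equations in $z$, whose H\"older coefficients depend smoothly on $x$, coupled by a bounded operator of order zero. Schauder theory and iteration on the coupling give a solution $W^\eps$ all of whose $x$-derivatives are bounded in $C^{1+\alpha/2,2+\alpha}$.

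The upwind operator is a combination of the differences $g(x)-g(x\pm\eps e_i)$ with nonnegative coefficients, so the maximum principle still holds. Now restrict the supremum in all norms to $j\le J$, where $(J+1)^2\ge1/\eps$. The restricted norms of $W^\eps$ are finite. Items (a)--(d) of Lemma~\ref{lem:rules} hold for the restricted norms uniformly in $\eps$ and $J$, with $D_i^\pm$ in place of $\nabla$. Indeed, for $j<J$ we write $D_i^\pm g$ as an average of translates of $\pa_{x_i}g$, and for $j=J$ we use that $D_i^\pm$ has norm at most $2/\eps\le2(J+1)^2$. The a priori estimate therefore applies. We let $J\to\infty$, and then $\eps\to0$ along a subsequence given by the Arzel\`a--Ascoli theorem.
\end{proof}

\section{Nonlinear estimates}\label{sec:nonlinear}

Set $q=1+\theta$ and $U=(w,\theta)$. The equations \eqref{eq:wq} read
\begin{equation}\label{eq:U}
\HH w=f+\NN_1(U),\qquad \HH\theta=\dv w+\NN_2(U),\qquad w|_{z=0}=0,\quad\pa_z\theta|_{z=0}=0,
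\end{equation}
where
\[
\NN_1(U)=-w\cdot\nabla w+(2\theta+\theta^2)\pa_z^2w,\qquad
\NN_2(U)=\theta\dv w-w\cdot\nabla\theta+(2\theta+\theta^2)\pa_z^2\theta .
\]
We work in the spaces $\EE^\delta=E^{\delta-1/2}_{2,2+\alpha}\times E^{\delta+1/2}_{2,2+\alpha}$. By Lemma~\ref{lem:E},
\begin{equation}\label{eq:embed}
\EE^0\subset E_{\infty,2+\alpha}^{-3/4}\times E_{\infty,2+\alpha}^{1/4}.
\end{equation}

\begin{proposition}\label{prop:U}
Let $u_\init,f$ be as in Theorem~\ref{thm:main} and $0<\tau_3<\tau_0$. For some $T=T(d,\alpha,\tau_0,\tau_3,M)$, system \eqref{eq:U} has a solution on $(0,T]$ with
\begin{equation}\label{eq:Ubound}
\|U\|_{G_{\tau_3}(\EE^0)}+\|w-S_Du_\init\|_{G_{\tau_3}(E_1^{-1/8})}\lesssim1 .
\end{equation}
It is a Lipschitz function of $(u_\init,f)$ in $G_{\tau_3}(\EE^0)$, and $w-S_Du_\init\to0$ in $L^1(0,R)$ as $t\to0$, for all $x$ and $R$. In case (ii) of the theorem, $U\in G_{\tau_3}(E^0_{\infty,2+\alpha}\times E^1_{\infty,2+\alpha})$. In case (iii), $w\to U^E$ pointwise as $z\to\infty$.
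\end{proposition}

The proof occupies the rest of this section.

\subsection{The initial layer}

On the time interval $(0,1]$, define $U^0=0$ and
\[
w^{n+1}=S_Du_\init+I_D\big(f+\NN_1(U^n)\big),\qquad \theta^{n+1}=I_N\big(\dv w^{n+1}+\NN_2(U^n)\big).
\]
Only finitely many steps are used, so we may lose some radius at each of them. In this subsection, $G(\BB)$ stands for $G_\tau(\BB)$ for every $\tau<\tau_0$. We claim that
\begin{equation}\label{eq:iter}
U^{n+1}-U^n\in G(\EE^{n/8}).
\end{equation}
For $n=0$, this follows from Lemma~\ref{lem:heat}, as $f\in G(E^0_{\infty,\alpha})$. Next, let $U,\tilde U\in G(\EE^0)$ with $U-\tilde U\in G(\EE^\delta)$, $\delta\ge0$. Lemma~\ref{lem:gevrey}(a) and Lemma~\ref{lem:E}(b) give
\begin{equation}\label{eq:Ndiff}
\NN_1(U)-\NN_1(\tilde U)\in G(E^{\delta-1}_{1,\alpha}),\qquad \NN_2(U)-\NN_2(\tilde U)\in G(E^{\delta}_{1,\alpha}).
\end{equation}
In the cubic terms, the extra factor $\theta$ is bounded by \eqref{eq:embed}. Now $I_D$ maps $E_1^{\delta-1}$ into $E_1^{\delta-1/8}\subset E_2^{\delta-3/8}$. Also $E_1^\delta\subset E_2^{\delta-3/8}$, and $I_N$ maps the latter space into $E_2^{\delta+5/8}$. The next difference thus lies in $G(\EE^{\delta+1/8})$, which proves \eqref{eq:iter}.

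We take $(w^\app,\theta^\app)=U^8$ as approximate solution, and set $q^\app=1+\theta^\app$. Then
\begin{equation}\label{eq:app}
(w^\app,\theta^\app)\in G(\EE^0),\qquad w^\app-S_Du_\init=I_DF^\app\quad\text{with }F^\app\in G(E_{1,\alpha}^{-1}).
\end{equation}
By \eqref{eq:Ndiff} with $\delta=\frac78$ and Lemma~\ref{lem:E}(a), the errors $\RR_i=\NN_i(U^8)-\NN_i(U^7)$ satisfy
\[
\RR_1\in G(E^{-5/8}_{\infty,\alpha}),\qquad\RR_2\in G(E^{3/8}_{\infty,\alpha}).
\]
All these objects are finite sums of bounded multilinear expressions in $(u_\init,f)$. They are therefore bounded and Lipschitz on the ball of radius $M$.

\subsection{The remainder}

We look for $w=w^\app+W$ and $\theta=\theta^\app+\Theta$. With $L$ as in \eqref{eq:wq}, system \eqref{eq:U} is equivalent to $LW=F_1$, $L\Theta=F_2$, where
\begin{align*}
F_1&=\RR_1-W\cdot\nabla w^\app+(q+q^\app)\,\Theta\,\pa_z^2w^\app,\\
F_2&=\RR_2+q\dv W+\Theta\dv w^\app-W\cdot\nabla\theta^\app+(q+q^\app)\,\Theta\,\pa_z^2\theta^\app .
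\end{align*}
Fix $\tau\in(\tau_3,\tau_0)$ in the definition of $M_j$. For pairs that satisfy the boundary conditions, let
\[
\|(W,\Theta)\|_{X_\nu}=\tn W_{2+\alpha,1/8,\nu}+\tn\Theta_{2+\alpha,1,\nu+1}.
\]
The closed unit ball of $X_0$ is complete for the distance of $X_1$. Given $(W,\Theta)$ in this ball, we form $L,F_1,F_2$ and solve $LW'=F_1$, $L\Theta'=F_2$ by Proposition~\ref{prop:linear}. This is possible because $\tn w_{\alpha,-3/4,1}+\tn{q^2-1}_{\alpha,1/4,1}$ is bounded independently of $T$.

By \eqref{eq:embed} and Lemma~\ref{lem:rules}(a),(e), the following functions are bounded in $\tn\cdot_{\alpha,a,\nu}$:
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|cccccccccc}
&\nabla w^\app&\pa_z^2w^\app&\nabla\theta^\app&\pa_z^2\theta^\app&W&\nabla W&\pa_z^2W&\Theta&\nabla\Theta&\pa_z^2\Theta\\\hline
a&-\frac34&-\frac74&\frac14&-\frac34&\frac18&\frac18&-\frac78&1&1&0\\
\nu&0&0&0&0&0&2&2&1&3&3
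\end{array}
\]
In a product, the exponents $a$ add up and the largest $\nu$ is kept. Hence
\[
\tn{F_1}_{\alpha,-3/4,1}+\tn{F_2}_{\alpha,1/8,2}\lesssim1 .
\]
Proposition~\ref{prop:linear} only requires the time exponents $-\frac{13}{16}$ and $\frac1{16}$. Thus $\|(W',\Theta')\|_{X_0}\lesssim T^{1/16}$, and the ball is stable for small $T$.

For a second point $(\tilde W,\tilde\Theta)$ of the ball, we have
\begin{align*}
L(W'-\tilde W')&=F_1-\tilde F_1-(w-\tilde w)\cdot\nabla\tilde W'+(q^2-\tilde q^2)\pa_z^2\tilde W',\\
L(\Theta'-\tilde\Theta')&=F_2-\tilde F_2-(w-\tilde w)\cdot\nabla\tilde\Theta'+(q^2-\tilde q^2)\pa_z^2\tilde\Theta'.
\end{align*}
The table applies to $(\tilde W',\tilde\Theta')$. With $\nu$ increased by one, it applies to $(W-\tilde W,\Theta-\tilde\Theta)$, the bound being the $X_1$ distance. So this distance controls the two right sides in $\tn\cdot_{\alpha,-3/4,2}$ and $\tn\cdot_{\alpha,1/8,3}$ respectively. By Proposition~\ref{prop:linear}, the map is Lipschitz in $X_1$ with constant $O(T^{1/16})$, and has a fixed point for small $T$. The same identities, with varying $w^\app,\theta^\app,\RR_i$, show that the fixed point is Lipschitz in $X_1$ with respect to the data.

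Take $T$ so small that $\tau_3<\tau\ee^{-T^\kappa}$. Lemma~\ref{lem:rules}(e) gives
\[
X_1\subset G_{\tau_3}(E^{1/8}_{\infty,2+\alpha}\times E^1_{\infty,2+\alpha}).
\]
With \eqref{eq:app} and Lemmas~\ref{lem:E} and~\ref{lem:heat}, this proves \eqref{eq:Ubound} and the Lipschitz dependence. Finally, $F^\app$ is integrable on each strip, uniformly, so $I_DF^\app+W\to0$ in $L^1(0,R)$ as $t\to0$.

\subsection{Bounded data and behaviour at infinity}

In case (ii), Lemmas~\ref{lem:E} and~\ref{lem:heat} show by induction that $U^n\in G(E^0_{\infty,2+\alpha}\times E^1_{\infty,2+\alpha})$, since the terms $\NN_i(U^n)$ are then in $G(E^0_{\infty,\alpha})$. The remainder has the required bound as well.

In case (iii), consider the functions $g\in E^a_p$ for which there is $g^\infty=g^\infty(t)\in E^a_p$ such that the norm of $g-g^\infty$ on the strip $m$ tends to $0$ as $m\to\infty$. They form a closed subspace, so this property passes to $x$-derivatives. It is preserved by the operations of Lemma~\ref{lem:E}. By the last statement of Lemma~\ref{lem:heat}, it holds for $S_Du_\init$ and is preserved by $I_D$ and $I_N$; on arguments independent of $z$, the effect of the wall decays like a Gaussian. Hence $w^\app,\theta^\app,\RR_i$ have this property, and the limit of $w^\app$ is $U^E(0,x)+\int_0^t(F^\app)^\infty$.

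Next, suppose that $b,c,F$ in Proposition~\ref{prop:linear} have pointwise limits as $z\to\infty$. Any sequence of translates $W(t,x,z+z_n)$ with $z_n\to\infty$ has a subsequence that converges to an $O(t^a)$ solution of the limit equation on $z\in\R$. By the maximum principle, this solution is unique, hence independent of $z$ and of the sequence. So $W$ has a pointwise limit, and so do its $x$-derivatives, by equicontinuity. This property holds along the fixed point iteration started at $0$, and therefore at the fixed point.

The limit $w^\infty$ of $w$ solves $\pa_tw^\infty+w^\infty\cdot\nabla w^\infty=f$ and satisfies $|\nabla w^\infty|\lesssim t^{-3/4}$. It tends to $U^E(0,\cdot)$ locally uniformly as $t\to0$, because $(F^\app)^\infty$ is continuous in $x$ with values in $L^1(0,T)$. Gronwall's lemma along the trajectories of $U^E$ gives $w^\infty=U^E$. This completes the proof of Proposition~\ref{prop:U}.

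\section{Control in the original variables}\label{sec:euler}

Fix $\tau_1<\tau_2<\tau_3<\tau_0$ and let $U$ be given by Proposition~\ref{prop:U}. By \eqref{eq:embed}, after restricting $U$ to a shorter time interval, $\theta$ is as small as we wish in $G_{\tau_3}(E^0_{\infty,\alpha})$. The Neumann series for $h=1/q$ then shows that $|h-1|\le\frac12$ and $h-1\in G_{\tau_3}(E^{1/2}_{2,\alpha})$, with Lipschitz dependence on $\theta$. We define
\[
Y(t,x,z)=\int_0^zh\,\dd z',\qquad Z(t,x,\cdot)=Y(t,x,\cdot)^{-1}.
\]
Writing $g\circ Z$ for $g(t,x,Z(t,x,y))$, we set
\[
u=w\circ Z,\qquad v=(\pa_tY+w\cdot\nabla Y+\pa_zq)\circ Z .
\]

\subsection{The equation and the low order bounds}

\begin{lemma}\label{lem:back}
The pair $(u,v)$ is a classical solution of \eqref{eq:P} that satisfies \eqref{eq:low}. Moreover, $u(t,x,\cdot)\to u_\init(x,\cdot)$ in $H^{-1}(0,R)$ as $t\to0$, for all $x$ and $R$.
\end{lemma}
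\begin{proof}
In the variables $(t,x,z)$, the derivatives $\pa_t,\nabla,\pa_y$ become $\pa_t-q\pa_tY\pa_z$, $\nabla-q\nabla Y\pa_z$ and $q\pa_z$. Our choice of $v$ therefore gives
\[
(\pa_t+u\cdot\nabla+v\pa_y-\pa_y^2)(g\circ Z)=(Lg)\circ Z,
\]
and $g=w$ yields the momentum equation. Multiplying $Lq=q\dv w$ by $-h^2$, we find $\pa_th+\dv(hw)+\pa_z^2q=0$. With $\Psi=\int_0^zhw\,\dd z'$, the Neumann condition gives
\begin{equation}\label{eq:Y}
\pa_tY=-\dv\Psi-\pa_zq,\qquad v=(w\cdot\nabla Y-\dv\Psi)\circ Z=-\dv(\Psi\circ Z).
\end{equation}
As $\Psi\circ Z=\int_0^yu\,\dd y'$, we obtain the rest of \eqref{eq:P}.

To estimate $\Psi$, we split $hw=S_Du_\init+(w-S_Du_\init)+(h-1)w$. By \eqref{eq:SD}, the integral of the first term over $(0,z)$ is $O(t^{-1/4}+z)$. The other two terms lie in $E_1^{-1/8}$, so they contribute $O(t^{-1/8}(1+z))$. The same holds for the $x$-derivatives, hence $|\nabla^j\Psi|\lesssim t^{-1/4}\rho(t,z)$ for $j\le2$. Since $|\nabla\pa_zq|\lesssim t^{-1/4}$ and $\nabla Y\to0$ as $t\to0$, \eqref{eq:Y} gives
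\[
|\nabla Y|\lesssim t^{3/4}\rho,\qquad |v|\lesssim t^{-1/4}\rho .
\]
In the new variables, $\pa_yu$, $\pa_y^2u$, $\nabla u$ and $\nabla\pa_yu$ are respectively
\[
q\pa_zw,\qquad (q\pa_z)^2w,\qquad \nabla w-\nabla Y\,q\pa_zw,\qquad \nabla(q\pa_zw)-\nabla Y\,(q\pa_z)^2w .
\]
By Lemma~\ref{lem:E}, $\low g\lesssim t^a\|g\|_{E_2^a}$, and \eqref{eq:low} follows from \eqref{eq:Ubound}.

Finally, fix $x$. By \eqref{eq:SD} and Proposition~\ref{prop:U}, we can write $w(t)=\pa_z\psi(t)$, where $\psi(t)\to\psi_0$ in $L^2(0,R)$ for all $R$ and $\pa_z\psi_0=u_\init$. Then $u=\pa_y(\psi\circ Z)-(\theta w)\circ Z$. As $t\to0$, $\pa_yZ\to1$ uniformly, so $\psi\circ Z\to\psi_0$ in $L^2(0,R)$. Since $\theta w\in E_1^0$, the last term tends to $0$ in $L^1(0,R)\subset H^{-1}(0,R)$ by Lemma~\ref{lem:E}(c).
\end{proof}

\subsection{The Gevrey bounds}

Tangential derivatives at fixed $y$ involve $z$-derivatives of $U$ of all orders. We control them by the local size
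\[
\mu(t,x,z)=\sum_Q\sum_{j\ge0}\frac{\tau_3^j}{(j!)^2}\Big(t\,|\nabla^jw(\cdot,x,\cdot)|_{2+\alpha,Q}+|\nabla^j\theta(\cdot,x,\cdot)|_{2+\alpha,Q}\Big),
\]
where $Q$ runs over the boundedly many cells that meet $[t/2,t]\times[z-\sqrt t,z+\sqrt t]$. By \eqref{eq:Ubound} and Minkowski's inequality,
\begin{equation}\label{eq:mu}
\mu\lesssim t^{1/4},\qquad \sup_{x,m}\int_0^T\!\!\int_m^{m+1}(\mu/t)^2\,\dd z\,\dd t\lesssim1,\qquad\text{and }\mu\lesssim t\text{ in case (ii)}.
\end{equation}

\begin{lemma}\label{lem:analytic}
Let $T$ be small enough. For $0<t_0\le T$, $z_0>0$, $\ell=\frac12\min(z_0,\sqrt{t_0})$ and $m\in\N$,
\[
|\pa_z^m(t_0w,\theta)(t_0,\cdot,z_0)|_{\tau_2,x}\le C^{m+1}\,m!\,\ell^{-m}\mu(t_0,x,z_0).
\]
\end{lemma}
\begin{proof}
We use powers of a fixed cutoff, as in \cite{Ka}. For $(s,\zeta)\in[-1,0]\times[-1,1]$, let
\[
V(s,x,\zeta)=(t_0w,\theta)(t_0+\ell^2s,x,z_0+\ell\zeta).
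\]
By \eqref{eq:U},
\[
(\pa_s-\pa_\zeta^2)V=b\,\pa_\zeta^2V+\mathcal P+(\ell^2t_0f,0),\qquad b=2\theta+\theta^2 .
\]
Here $\mathcal P$ is $\ell^2/t_0\le1$ times a fixed sum of terms linear in $\nabla V$ or bilinear in $(V,\nabla V)$. By interior Schauder estimates, $V$ and its $x$-derivatives are smooth in $\zeta$. We fix $x$, write $\mu=\mu(t_0,x,z_0)\le1$, and denote by $|\cdot|_\tau$ the norm $|\cdot|_{\tau,x}$ with values in the algebra $C^{\alpha/2,\alpha}([-1,0]\times[-1,1])$.

Let $\chi(s,\zeta)$ be smooth, with compact support in $(-1,0]\times(-1,1)$ and $\chi(0,0)=1$. For any $g$, put $g_m=\chi^m\pa_\zeta^mg/m!$, so that $(g\tilde g)_m=\sum_kg_k\tilde g_{m-k}$. For $m\ge3$ we apply the Schauder estimate to the compactly supported function $\chi^m\pa_\zeta^{m-2}V$. The term $f$ drops out, and derivatives falling on $\chi^m$ produce bounded multiples of $m\chi^{m-1}\pa_\zeta^{m-1}V$ and $m^2\chi^{m-2}\pa_\zeta^{m-2}V$. Dividing by $m!$, we get for $\tau\le\tau_3$
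\begin{equation}\label{eq:rec}
|V_m|_\tau\lesssim|V_{m-1}|_\tau+|V_{m-2}|_\tau+\sum_{k=0}^{m-2}|b_k|_\tau|V_{m-k}|_\tau+m^{-2}|\mathcal P_{m-2}|_\tau .
\end{equation}
Since $|b_0|_\tau\lesssim\mu\lesssim T^{1/4}$, the term $k=0$ can be absorbed. To justify this, one first truncates the sum over $j$ in $|V_m|_\tau$.

Let $\delta_0=\min(1,\tau_3-\tau_2)$. We show by induction that
\begin{equation}\label{eq:ind}
|V_m|_{\tau_3-\delta}\le C_0\,\mu\,\Lambda^{m-1}\delta^{-m}m^{-2}\qquad(m\ge1,\ 0<\delta\le\delta_0).
\end{equation}
We have $|V_m|_{\tau_3}\lesssim\mu$ for $m\le2$. This fixes $C_0$, independently of $\Lambda\ge1$. Let $m\ge3$. The induction hypothesis and $\sum_{0<i<k}i^{-2}(k-i)^{-2}\lesssim k^{-2}$ give
\[
|b_k|_{\tau_3-\delta}\lesssim\mu\Lambda^{k-1}\delta^{-k}k^{-2}\qquad(1\le k<m).
\]
Using Lemma~\ref{lem:gevrey}(a) and the hypothesis with $\delta(1-1/m)$ in place of $\delta$, we also get
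\[
|\nabla V_k|_{\tau_3-\delta}\lesssim m^2\delta^{-2}\,\mu\Lambda^k\delta^{-k}(k+1)^{-2}\qquad(0\le k\le m-2).
\]
Each remaining term on the right of \eqref{eq:rec}, with $\tau=\tau_3-\delta$, is thus $O(\mu\Lambda^{m-2}\delta^{-m}m^{-2})$, uniformly in $m,\delta,\Lambda$. A large $\Lambda$ closes the induction. We conclude by evaluating \eqref{eq:ind} at $(s,\zeta)=(0,0)$ with $\delta=\delta_0$.
\end{proof}

\begin{lemma}\label{lem:eulerian}
For $y>0$, we have $|u(t,\cdot,y)|_{\tau_2,x}\le C\ee^{Cy}\,t^{-1}\mu(t,x,Z(t,x,y))$.
\end{lemma}
\begin{proof}
Fix $(t,x_0,y)$. Let $z_0=Z(t,x_0,y)\le2y$ and $\ell=\frac12\min(z_0,\sqrt t)$. By Lemma~\ref{lem:analytic}, $w$ and $\theta$ extend holomorphically in $z$ to a neighbourhood of the disc $|\zeta-z_0|\le r$, where $r$ is a small fixed multiple of $\ell$. On this disc, $t|w|_{\tau_2,x}+|\theta|_{\tau_2,x}\lesssim\mu(t,x,z_0)$. For small $T$, the functions $h$ and $Y$ extend too, with $|h-1|_{\tau_2,x}\le\frac12$. In particular, $Y$ is injective on the disc. For $x$ near $x_0$, the residue theorem gives
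\[
u(t,x,y)=\frac1{2\pi\mathrm i}\oint_{|\zeta-z_0|=r}\frac{(wh)(t,x,\zeta)}{g(x,\zeta)}\,\frac{\dd\zeta}r,\qquad g(x,\zeta)=\frac{Y(t,x,\zeta)-y}r .
\]
On the circle, $|g(x_0,\zeta)|\ge\frac12$. Since $h-1$ belongs to $G_{\tau_3}(E_2^{1/2})\subset G_{\tau_3}(E^{1/4}_\infty)$, Lemma~\ref{lem:E}(c) gives
\[
|Y(t,\cdot,z_0)-z_0|_{\tau_2,x_0}\lesssim\min\big(z_0,(1+z_0)\sqrt t\,\big)\lesssim(1+z_0)r .
\]
Adding $\int_{z_0}^\zeta h$, we find $|g(\cdot,\zeta)-g(x_0,\zeta)|_{\tau_2,x_0}\lesssim1+z_0$. The result follows from Lemma~\ref{lem:gevrey}(a),(b).
\end{proof}

\section{Existence and uniqueness}\label{sec:final}

\subsection{Existence and dependence on the data}

Lemma~\ref{lem:eulerian} and \eqref{eq:mu} give \eqref{eq:pointwise}, as well as \eqref{eq:high} with $\beta=1$ and $\tau=\tau_2$. By Lemma~\ref{lem:back}, $(u,v)$ is a Gevrey solution. Items (ii) and (iii) of Theorem~\ref{thm:main} follow from Proposition~\ref{prop:U}, Lemma~\ref{lem:eulerian} and \eqref{eq:mu}.

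Consider two data at distance $\eps$. On bounded sets of $y$, we have $|Z-\tilde Z|\lesssim\eps\sqrt t$, because $h-\tilde h=O(\eps)$ in $E_2^{1/2}$. Convex combinations of $Z$ and $\tilde Z$ are uniformly bi-Lipschitz in $y$. Hence, uniformly in $x$,
\[
\|u-\tilde u\|_{L^2((0,T)\times(0,R))}\lesssim\|w-\tilde w\|_{L^2((0,T)\times(0,2R))}+\eps\|\sqrt t\,\pa_z\tilde w\|_{L^2((0,T)\times(0,2R))}\lesssim\eps .
\]
By \eqref{eq:LK} and the uniform bound at radius $\tau_2$, the solution depends continuously on the data in $G_\tau(L^2((0,T)\times(0,R)))$, for all $\tau<\tau_2$ and all $R$.

Let $\chi(y)$ be a smooth cutoff with bounded support, equal to $1$ on $[0,R]$. Then
\[
(\pa_t-\pa_y^2)(\chi u)=F:=\chi f-\chi\dv(u\otimes u)-\chi\pa_y(vu)-2\chi'\pa_yu-\chi''u .
\]
Locally in $y$, the $L^2_{t,y}$ norms of $u$ and $\nabla u$ control $u\otimes u$ in $L^1_tL^1_y$, $v$ in $L^2_tL^\infty_y$ and $vu$ in $L^1_tL^2_y$. By Lemma~\ref{lem:gevrey}(a), $F$ belongs to $G_{\tau_1}(L^1(0,T;H^{-1}(\R_+)))$ and depends continuously on the data. Duhamel's formula $\chi u=S_D(\chi u_\init)+I_DF$ completes the proof of (i).

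\subsection{Uniqueness}

It remains to prove the following statement, which needs no assumption on the data.

\begin{proposition}\label{prop:unique}
Two Gevrey solutions $(u,v)$ and $(\tilde u,\tilde v)$ on $(0,T]$ with the same $u_\init$ and $f$ coincide.
\end{proposition}

Let $(\hat u,\hat v)$ be their difference, $(\bar u,\bar v)$ their mean, and $\omega=\pa_y\bar u$. Then
\begin{equation}\label{eq:diff}
(\pa_t+\bar u\cdot\nabla+\bar v\pa_y-\pa_y^2)\hat u+\hat u\cdot\nabla\bar u+\hat v\,\omega=0 .
\end{equation}
We first show that $\hat u$ vanishes to infinite order at $t=0$. We say that $g=O(t^a)$ in $L^pL^r$ if, for some $\beta$ and all small $t$,
\[
\sup_x\|\ee^{-\beta y^2}g(\cdot,x,\cdot)\|_{L^p(0,t;L^r(\R_+))}\lesssim t^a .
\]
The notation $O(t^{a-})$ means $O(t^{a'})$ for all $a'<a$.

\begin{lemma}\label{lem:flat}
For every $a$, both $\hat u$ and $\nabla\hat u$ are $O(t^a)$ in $L^2L^2$.
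\end{lemma}
\begin{proof}
Let $F_1=\dv(\bar u\otimes\hat u+\hat u\otimes\bar u)$ and $F_2=\bar v\hat u+\hat v\bar u$. For small $t$,
\begin{equation}\label{eq:duh}
\hat u=-I_DF_1-\pa_yI_NF_2 .
\end{equation}
To see this, write Duhamel's formula for $\hat u$ cut off at $y\sim R$, and let $R\to\infty$ using \eqref{eq:high}. On the time interval $(0,t)$, Minkowski's inequality gives
\begin{gather*}
\|I_DF\|_{L^2L^2}\lesssim t^{1/4}\|F\|_{L^1L^1},\\
\|I_NF\|_{L^2L^\infty}\lesssim t^{1/4}\|F\|_{L^1L^2},\qquad \|\pa_yI_NF\|_{L^2L^2}\lesssim\|F\|_{L^1L^2}.
\end{gather*}
These bounds persist with Gaussian weights, for small $t$ and a larger $\beta$ on the left. Indeed, for the part of $F$ supported in $[n,n+1]$, we use them as they stand on $y\ge n/2$, and use the decay of the kernel on $y<n/2$.

By \eqref{eq:high}, all $x$-derivatives of $\bar u$ and $\hat u$ are $O(1)$ in $L^2L^2$, and those of $\psi=\int_0^y\hat u\,\dd y'$ are $O(1)$ in $L^2L^\infty$. By \eqref{eq:low}, $\bar v=O(t^{1/4})$ in $L^2L^\infty$.

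Assume that $\hat u=O(t^{a-})$ in $L^2L^2$, which is true for $a=0$. By \eqref{eq:LK}, the same holds for $\nabla\hat u$. Hence $F_1=O(t^{a-})$ in $L^1L^1$ and $F_2=O(t^{a-})$ in $L^1L^2$. Let $a'=a+\frac14$. Integrating \eqref{eq:duh} in $y$, we get $\psi=O(t^{a'-})$ in $L^2L^\infty$. By \eqref{eq:LK}, the same holds for $\hat v=-\dv\psi$. Therefore $F_2=O(t^{a'-})$ in $L^1L^2$, and \eqref{eq:duh} gives $\hat u=O(t^{a'-})$ in $L^2L^2$. The lemma follows by iteration.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
We use auxiliary unknowns of the kind introduced in \cite{DG,LMY}. We first truncate the tangential derivatives, so that no Gevrey estimate on these unknowns is needed.

\emph{Step 1: the auxiliary system.} For $K\ge1$, let $\nabla_K=P_K\nabla$ and $L_K=\pa_t+\bar u\cdot\nabla_K+\bar v\pa_y-\pa_y^2$. For $t_0>0$, define $A$ on $[t_0,T]$ by
\[
L_KA=-P_K\hat v,\qquad A|_{y=0}=0,\qquad A|_{t=t_0}=0 .
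\]
This is a family of heat equations in $y$, with drift and source $O(1+y)$, coupled by a bounded operator. Iteration on the coupling gives a solution that is $O(1+y)$. By local parabolic estimates, $\pa_yA$ and the local $L^2$ norms of $\pa_tA$ and $\pa_y^2A$ grow at most polynomially in $y$, uniformly in $x$. This justifies the energy estimates below.

Set $\lambda=\hat u-\omega A$ and $B=\pa_yA$. From \eqref{eq:diff} we obtain
\begin{align}
L_K\lambda&=g-\lambda\cdot\nabla\bar u-\Gamma A-\sum_i\bar u_i[\nabla_{K,i},\omega]A+2\pa_y\omega\,B,\label{eq:lambda}\\
L_KB&=\nabla_K\cdot\lambda+\sum_i[\nabla_{K,i},\omega_i]A+(\dv\bar u)B,\label{eq:B}
\end{align}
where
\[
g=\bar u\cdot(\nabla_K-\nabla)\hat u+\omega\,(P_K-1)\hat v,\qquad \Gamma=\omega\cdot\nabla\bar u+(\pa_t+\bar v\pa_y-\pa_y^2)\omega .
\]
At $y=0$, $\lambda$ vanishes and $B$ satisfies the Neumann condition in the weak sense. By \eqref{eq:P}, $(\pa_t-\pa_y^2)\omega$ is the mean of $-\pa_y(u\cdot\nabla u+v\pa_yu)$ over the two solutions. So \eqref{eq:low} gives
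\begin{equation}\label{eq:coef}
\low{\Gamma/\rho}+|\pa_y\omega|\lesssim t^{-7/4},\qquad\low{\nabla\omega/\rho}\lesssim t^{-1},\qquad |\bar u|+|\nabla\bar u|/\rho\lesssim t^{-3/4}.
\end{equation}

\emph{Step 2: weighted bounds.} For an increasing function $\beta(t)\ge1$, let $\|\cdot\|$ and $\ip\cdot\cdot$ be the norm and scalar product of
\[
L^2\big(\ee^{-2\beta(t)y^2}(1+|x|^2)^{-d}\,\dd x\,\dd y\big).
\]
The constants in this step, and $C_0,C_1$ below, do not depend on $K$, $t_0$ or $\beta$.

At fixed $(t,x)$, the function $a=\ee^{-\beta y^2}A$ satisfies
\[
\|\ee^{-\beta y^2}B\|_{L^2_y}^2=\|\pa_ya\|_{L^2_y}^2+4\beta^2\|ya\|_{L^2_y}^2-2\beta\|a\|_{L^2_y}^2\gtrsim\|a\|_{H^1_y}^2+\|ya\|_{L^2_y}^2,
\]
because the first Dirichlet eigenvalue of $-\pa_y^2+4\beta^2y^2$ on $\R_+$ is $6\beta$. Multiplication by an $L^2_\uloc$ function maps $H^1$ into $L^2$. Writing $c=c/\rho+t^{1/8}y\,c/\rho$, we deduce for any coefficient $c=c(y)$ that
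\begin{equation}\label{eq:hardy}
\|\ee^{-\beta y^2}cA/\rho\|_{L^2_y}+t^{1/8}\|\ee^{-\beta y^2}cA\|_{L^2_y}\lesssim\low{c/\rho}\,\|\ee^{-\beta y^2}B\|_{L^2_y}.
\end{equation}

The operator $\nabla_K$ is the convolution with an odd kernel $k_K$ such that, for every $n$,
\[
\int(K^{-1}+|x|)\,|k_K(x)|\,(1+|x|)^n\,\dd x\le C_n .
\]
In particular $\|\nabla_K\phi\|\lesssim K\|\phi\|$. Symmetrizing the double integral in $(x,x')$ gives
\[
|\ip{\bar u\cdot\nabla_K\phi}\phi|\lesssim t^{-3/4}\ip{\rho\phi}\phi .
\]
The commutator $[\nabla_K,\omega]$ has kernel $k_K(x-x')(\omega(x')-\omega(x))$. Hence \eqref{eq:coef} and \eqref{eq:hardy} yield
\[
\|\rho^{-1}[\nabla_K,\omega]A\|\lesssim t^{-1}\|B\|,\qquad t^{-3/4}\|[\nabla_K,\omega]A\|+\|\Gamma A\|\lesssim t^{-15/8}\|B\| .
\]
The weighted inequality for $a$, applied with $(P_K-1)\hat v$ in place of $A$, also gives
\[
\|g\|\lesssim t^{-5/4}\|(1-P_K)\nabla\hat u\| .
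\]

\emph{Step 3: the energy estimate.} We test \eqref{eq:lambda} against $\phi=\lambda$ and \eqref{eq:B} against $\phi=B$. The dissipation $\|\pa_y\phi\|^2$ absorbs $4\beta\ip{y\pa_y\phi}\phi$ and $\ip{\bar v\pa_y\phi}\phi$, at the cost of $8\beta^2\|y\phi\|^2+Ct^{-1/2}\|\rho\phi\|^2$. For the commutator in \eqref{eq:B}, we use
\[
t^{-1}\|B\|\,\|\rho B\|\lesssim t^{-1}\|B\|^2+t^{-3/4}\|yB\|^2 .
\]
The weight produces the good term $\beta'\|y\phi\|^2$. It absorbs all terms in $\|y\phi\|^2$ if
\begin{equation}\label{eq:beta}
\beta'=8\beta^2+C_1t^{-3/4}
\end{equation}
with $C_1$ large. We are left with
\[
\frac{\dd}{\dd t}\|\lambda\|^2\lesssim t^{-3/4}\|\lambda\|^2+t^{-15/8}\|B\|\|\lambda\|+\|g\|\|\lambda\|,\qquad
\frac{\dd}{\dd t}\|B\|^2\lesssim t^{-1}\|B\|^2+K\|\lambda\|\|B\| .
\]
So $\mathcal E=(\|\lambda\|^2+K^{-1}t^{-15/8}\|B\|^2)^{1/2}$ satisfies
\begin{equation}\label{eq:energy}
\mathcal E'\le C_0\big(t^{-1}+\sqrt K\,t^{-15/16}\big)\mathcal E+C_0t^{-5/4}\|(1-P_K)\nabla\hat u\| .
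\end{equation}
Moreover, $\mathcal E(t_0)=\|\hat u(t_0)\|$ and $\|\hat u(t)\|\le C(t)\sqrt K\,\mathcal E(t)$.

\emph{Step 4: conclusion.} Let $t_*\ge0$ be the largest time up to which $\hat u=0$, and suppose that $t_*<T$. Choose $\beta_0\ge1$ so large that \eqref{eq:high} holds for both solutions with $\beta=\beta_0$, and that so does Lemma~\ref{lem:flat} with $a=2C_0+3$. Solve \eqref{eq:beta} with $\beta(t_*)=\beta_0$ on a short interval. For $t_*<t_0<t$ in this interval, \eqref{eq:energy} gives
\[
\|\hat u(t)\|\le C(t)\sqrt K\,\ee^{16C_0\sqrt K(t^{1/16}-t_*^{1/16})}\Big(t_0^{-C_0}\|\hat u(t_0)\|+\int_{t_*}^ts^{-C_0-5/4}\|(1-P_K)\nabla\hat u\|\,\dd s\Big).
\]
The first term in the bracket tends to $0$ along some sequence $t_0\to t_*$. This follows from continuity if $t_*>0$, and from Lemma~\ref{lem:flat} if $t_*=0$. By the Cauchy--Schwarz inequality, the integral is at most a constant times
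\[
\Big(\int_{t_*}^ts^{-2C_0-5/2}\|\nabla\hat u\|\,\dd s\Big)^{1/2}\Big(\int_{t_*}^t\|(1-P_K)\nabla\hat u\|\,\dd s\Big)^{1/2}.
\]
The first factor is finite by our choice of $a$. The second is $O(\ee^{-c\sqrt K})$ by \eqref{eq:high} and Lemma~\ref{lem:gevrey}(c), with $c>0$ independent of $t$. Letting $K\to\infty$, we get $\hat u(t)=0$ for all $t$ close to $t_*$, a contradiction.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Optimality of the normal regularity}\label{sec:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $\phi\in C_c^\infty(0,\infty)$ with $\|\phi\|_{L^2}=2$. Let $\chi=\chi_1(x)\chi_2(y)$ be a test function with $\chi_2=1$ near the support of $\phi$ and $\int\cos^2(x_1)\,\pa_{x_1}\chi_1\,\dd x=1$. We set
\[
g_n(y)=\phi(y)\sin(ny),\qquad u^n_\init=\sqrt A\,\cos(x_1)\,g_n'(y)\,e_1 .
\]
The norm of $u_\init^n$ is $O(1)$ in $G_{\tau_0}(H^{-1}(\R))$ and $O(n^{1+s})$ in $G_{\tau_0}(H^s(\R))$. The solutions thus exist on a common interval, where all previous bounds hold uniformly in $n$. Testing \eqref{eq:P} against $\chi$ gives
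\[
\int u_1^n(t)\chi=\int u^n_{\init,1}\chi+\int_0^t\!\!\int\big(u_1^n\pa_y^2\chi+v^nu_1^n\pa_y\chi\big)+\int_0^t\!\!\int u_1^n\,u^n\cdot\nabla\chi .
\]
The first term on the right tends to $0$ as $n\to\infty$. The second is $O(t^{1/4})$ by \eqref{eq:low}. In the variable $z$, the third is
\[
\int_0^t\!\!\int w_1^n\,w^n\cdot(\nabla\chi)(x,Y^n)\,h^n .
\]
On $(0,t)\times(0,R)$, we have $|h^n-1|+|Y^n-z|\lesssim t^{1/4}$, and $w^n$ is bounded in $L^2$. By \eqref{eq:Ubound} and $E_1^{-1/8}\subset E_2^{-3/8}$, the $L^2$ norm of $w^n-S_Du^n_\init$ on this set is $O(t^{1/8})$. The third term therefore equals
\[
A\int_0^t\!\!\int_0^\infty|\pa_zS_Ng_n|^2\chi_2\,\dd z\,\dd t'+O(t^{1/8}).
\]
The functions $g_n$ tend weakly to $0$ in $L^2$ and have a fixed compact support. Hence $S_N(t)g_n\to0$ in $L^2$ for $t>0$, and $\pa_zS_Ng_n\to0$ in $L^2((0,t)\times\{\chi_2\ne1\})$, since both operators have square integrable kernels. By the energy identity, the last double integral has the same limit as
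\[
\tfrac12\big(\|g_n\|_{L^2}^2-\|S_N(t)g_n\|_{L^2}^2\big),
\]
namely $\frac14\|\phi\|_{L^2}^2=1$. This proves the estimate. For the last assertion, let $A\to\infty$, and for each $A$ choose first $t$ small and then $n$ large.
\end{proof}

\end{document}
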